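# Galois orbits of special points at polynomially small scales

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the Galois orbit of a special point on an arbitrary Shimura variety at scales that are a fixed negative power of $M$, the least complexity of a proper special subvariety through the point. Up to a logarithm of the discriminant, the proportion of conjugates in a set is at most a power of the volume of a thin neighbourhood of that set. Unless $M$ is extremely small compared with the discriminant, the orbit equidistributes in almost all balls of polynomially small radius, and against functions with logarithmic singularities along special subvarieties. The proof sieves the period points of the conjugates modulo split primes. These primes are supplied by the recently obtained zero-free half-plane for Dedekind zeta functions.

## 1. Introduction

Duke's theorem says that the conjugates of a CM point of large discriminant fill the modular curve uniformly [Duk88]. Since its error term is a power of the discriminant, it also controls the conjugates in polynomially shrinking sets and near logarithmic singularities. Such finer information underlies the study of local statistics [BRS, HR22] and the finiteness theorems of [Hab15, HP17]. For a general Shimura variety, equidistribution at a fixed scale is a conjecture of Zhang [Zha05]; see also [KY14]. We know of no estimate at polynomial scale in the literature outside groups of type $A_1$. Here we prove such estimates on every Shimura variety.

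Two features of a special point make this possible. Its Hodge filtration is an algebraic point of a flag variety, of polynomially bounded height. Moreover, the Frobenius element at a split prime moves the special point to a Hecke neighbour, and this neighbour determines the filtration modulo the prime. Concentration of the orbit in a small set therefore confines many algebraic points to few residue classes modulo many primes.

Let $(G,X)$ be a Shimura datum with $G$ adjoint and nontrivial. Let $K\subset G(\mathbb A_f)$ be compact open, and put
$$S=G(\mathbb Q)\backslash X\times G(\mathbb A_f)/K,\qquad d=\dim_{\mathbb C}S.$$
We give $S$ its locally symmetric metric and its invariant probability measure $\operatorname{vol}$. We write $U_r$ for the open $r$-neighbourhood of a set $U$.

Let $x\in S$ be a special point with Mumford–Tate torus $T$ and reflex field $E$. The degree of $E$ is bounded in terms of $G$. Let $\mu_x$ be the uniform probability measure on $\operatorname{Gal}(\overline{\mathbb Q}/E)\cdot x$. Let $\operatorname{vol}_x$ be the measure that is proportional to $\operatorname{vol}$ on each connected component of $S$ and gives that component the same mass as $\mu_x$.

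A connected $\mathbb Q$-subgroup $L$ with $T\subset L\subset G$ defines a special subvariety through $x$. Its complexity $\operatorname{ht}_x(L)\ge1$ is the covolume of $\operatorname{Lie}L$ in the polarized integral Hodge structure that $x$ puts on $\operatorname{Lie}G$ (§2.1). Set
$$D=\operatorname{ht}_x(T),\qquad M=\min_{T\subset L\subsetneq G}\operatorname{ht}_x(L),\qquad \mathcal L=\log(16D).$$
Thus $D$ plays the role of the discriminant, and $M\le D$.

**Theorem 1.1.** *There is $\delta>0$ such that the following hold for every special point $x\in S$, with $r=M^{-\delta}$.*

1. *For every Borel set $U\subset S$,*
$$\mu_x(U)\ll \mathcal L\,\bigl(\operatorname{vol}(U_r)+r\bigr)^{1/(d+1)}.$$
2. *For every $f:S\to[-1,1]$ with Lipschitz constant at most $1/r$,*
$$|\mu_x(f)-\operatorname{vol}_x(f)|\ll\eta(x):=\mathcal L\exp\Bigl(-\delta\,\frac{\log M}{\log\mathcal L}\Bigr).$$

*The number $\delta$ and the implied constants depend only on $S$.*

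Call a sequence of special points *admissible* if $\log M/(\log\mathcal L)^2\to\infty$. Along such a sequence $\eta\ll_B\mathcal L^{-B}$ for every $B$. Any sequence with $D\to\infty$ and $M\ge D^{c}$, for a fixed $c>0$, is admissible.

If $T$ is a maximal torus and the Galois group permutes its roots transitively, then $M=D$. This is the case for the points of a Picard modular surface with complex multiplication by a sextic field. For a Weyl CM point of $\mathcal A_g$, the only group strictly between $T$ and $G$ is that of the Hilbert modular variety through the point.

**Corollary 1.2.** *For $M^{-\delta}\le r\le1$,*
$$\int_S\bigl|\mu_x(B(z,r))-\operatorname{vol}_x(B(z,r))\bigr|\,dz\ll\eta(x)\,r^{2d}.$$

Along an admissible sequence, almost every ball of radius $M^{-\delta}$ thus contains asymptotically the expected number of conjugates.

**Corollary 1.3.** *Let $\Sigma\subset S$ be a finite union of special subvarieties of dimension less than $d$, and let $\Omega$ be a finite set meeting every component of $S$. Let $f$ be continuous on $S\smallsetminus\Sigma$, with $|f|\ll1+\psi$, where*
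$$\psi(y)=\operatorname{dist}(y,\Omega)+\log^+\frac1{\operatorname{dist}(y,\Sigma)}.$$
*Along any admissible sequence the orbits eventually avoid $\Sigma$, and $\mu_x(f)-\operatorname{vol}_x(f)\to0$.*

When $S$ is compact, this applies to the logarithm of the Petersson norm of any modular form whose divisor is special.

### Strategy of the proof

*Invariance.* Each split prime $\mathfrak p$ of $E$ gives an element $a_{\mathfrak p}\in G(\mathbb Q_p)$ that preserves an adelic lift of $\mu_x$. Hence $\mu_x(U)$ is the average, over the points $y$ of the orbit, of the proportion of primes for which $ya_{\mathfrak p}\in U$.

*The sieve.* The Hodge cocharacter is minuscule, so a point has only $O(p^d)$ Hecke neighbours. If $U$ is small, few of them lie in $U$. The period points that often move into $U$ then occupy few residue classes, and an auxiliary polynomial of small degree vanishes at all of them.

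*Hypersurfaces.* A minimal subvariety containing many period points is stable under many rational elements of $G$ of small height. These produce a proper subgroup of small height that contains $T$, which the definition of $M$ forbids. This proves Theorem 1.1(1).

*Amplification.* We average a test function over the $2^k$ subproducts of $k$ elements $a_{\mathfrak q}$. The average is small outside a set of exponentially small volume. Applying the first part to that set gives Theorem 1.1(2).

### Relation to earlier work

In type $A_1$, quantitative equidistribution follows from Waldspurger's formula and subconvexity [Zha05, Ven10]. Products of curves are treated in [Kha19, BBK, Kim26]. For tori of higher rank in $\mathrm{PGL}_n$, measure rigidity gives equidistribution without a rate [ELMV11, OAI26b]. That method needs a torus that is noncompact at a fixed place.

Several ideas below are borrowed.

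- The auxiliary polynomial is a higher-dimensional form of Gallagher's larger sieve [Gal71], in the manner of Helfgott–Venkatesh [HV09] and Walsh [Wal12].
- Intersecting a variety with its translates at split primes is Edixhoven's method [Edi98]. We use it in the flag variety rather than in $S$.
- Amplification by torus elements goes back to [Ven10]. The average over $2^k$ products is used by Kim [Kim26], who passes to the orbit by counting pairs of embeddings.
- The cusp estimate adapts the inequalities of Eskin, Margulis and Mozes [EMM98].
- The quantities $D$ and $M$ are modelled on those of [ELMW]. Polynomial bounds for the heights of period points are due to [PT13, DO16].

One input is so far available only in preprints: the zero-free half-plane (S1) of §2.2, due to Cureton–Thorner [CT26] and Liu [Liu26] after [OAI26a]. It is needed only for $\zeta_E$.

### What remains open

The error $\eta$ falls short of a power of $M$, and the scale $M^{-\delta}$ is far from the mean spacing of the orbit. We also obtain nothing when $M$ is at most a fixed power of $\log D$. In particular, the theorem gives Zhang's conjecture only for admissible sequences.

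### Organization

Section 2 sets up heights and the adelic orbit. Section 3 treats hypersurfaces, and Section 4 contains the sieve. Section 5 proves Theorem 1.1 and its corollaries. Appendix A proves the cusp estimate. A list of notation follows the references.

## 2. The orbit and its heights

The letter $C$ denotes a constant that depends only on $S$ and may change from line to line.

### 2.1. Heights and measures

Let $G$ act on $\mathfrak g=\operatorname{Lie}G$ by the adjoint representation, and put $N=\dim G$. Fix a $K$-stable lattice $\mathfrak g_{\mathbb Z}$ closed under the bracket. Fix $h_0\in X$, with compact stabilizer $K_\infty\subset G(\mathbb R)$. The negative $b$ of the Killing form is integral on $\mathfrak g_{\mathbb Z}$, and $b(u,h_0(i)w)$ is a $K_\infty$-invariant inner product.

A *tensor space* is a representation $V$ built from $\mathfrak g$ and the trivial representation by sums, tensor products and exterior powers. It inherits a lattice, the form $b$ and the inner product, and hence a norm at every place. Only finitely many tensor spaces will occur. For $g\in G(\mathbb A)$ and $0\ne v\in V(\mathbb Q)$, put
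$$\operatorname{ht}(v;g)=\prod_{w\le\infty}\|g_w^{-1}v\|_w,\qquad V(g)=V(\mathbb Q)\cap g_fV_{\widehat{\mathbb Z}}.$$
The height depends only on the line $\mathbb Qv$. It satisfies $\operatorname{ht}(\gamma v;\gamma g)=\operatorname{ht}(v;g)$ for $\gamma\in G(\mathbb Q)$, and it equals $\|g_\infty^{-1}v\|$ when $v$ is primitive in the lattice $V(g)$. The height of a subspace is that of its Plücker vector.

Put $[G]=G(\mathbb Q)\backslash G(\mathbb A)$, so that $S=[G]/K_\infty K$. Write $x=[h,g_f]$, choose $g_\infty$ carrying $h_0$ to $h$, and let $g=(g_\infty,g_f)$. Define
$$\operatorname{ht}_x(L)=\operatorname{ht}(\operatorname{Lie}L;g).$$
Since $g_\infty^{-1}T(\mathbb R)g_\infty\subset K_\infty$, the torus $T$ has no nontrivial rational character. It therefore fixes every rational vector whose line it preserves. In particular, $\operatorname{ht}(\operatorname{Lie}L;tg)=\operatorname{ht}_x(L)$ for $L\supset T$ and $t\in T(\mathbb A)$.

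Let $\lambda$ be the Hodge cocharacter of $h$. Its field of definition is $E\subset\mathbb C$, its Galois conjugates generate $T$, and $\bar\lambda=\lambda^{-1}$. It is nontrivial in each $\mathbb Q$-simple factor of $G$. Its weight spaces in $\mathfrak g_E$ are $\mathfrak g^{-1},\mathfrak g^0,\mathfrak g^1$, with $\dim\mathfrak g^{\pm1}=d$.

The norm of $\lambda$ gives a homomorphism $\mathbb A_E^\times\to T(\mathbb A)$. Let $\mathcal C$ be the closure of its image in the compact group $T(\mathbb Q)\backslash T(\mathbb A)$. Let $\nu$ be the image in $[G]$ of the Haar probability measure of $\mathcal C$ under $t\mapsto tg$, and let $\mathcal Y$ be its support. By the reciprocity law for canonical models [Del79], $\nu$ projects to $\mu_x$.

If $\mathfrak p$ is a prime of $E$ with $E_{\mathfrak p}=\mathbb Q_p$, then $\lambda$ gives a cocharacter $\lambda_{\mathfrak p}$ of $T_{\mathbb Q_p}$. By construction,
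$$\nu\text{ is invariant under right translation by }a_{\mathfrak p}=g_p^{-1}\lambda_{\mathfrak p}(p)\,g_p. \tag{2.1}$$

A *lift* is an element $\tilde y\in G(\mathbb A)$ lying over a point of $\mathcal Y$. It has the form $\gamma tg$, where $t\in T(\mathbb A)$ and $\gamma\in G(\mathbb Q)$ is unique modulo $T(\mathbb Q)$. We put $T_{\tilde y}=\gamma T\gamma^{-1}$ and $\lambda_{\tilde y}=\gamma\lambda\gamma^{-1}$.

Finally, let $B_r=\{u\in G(\mathbb R):\operatorname{dist}(uh_0,h_0)<r\}$.

### 2.2. Standard inputs

Choose a finite set $\Xi\subset G(\mathbb A_f)$ with $G(\mathbb A)=G(\mathbb Q)\,(G(\mathbb R)\times\Xi K)$. Choose $p_0$ so that for $p\ge p_0$ the following hold:

- the closure $\mathcal G$ of $G$ in $\mathrm{GL}(\mathfrak g_{\mathbb Z_p})$ is reductive;
- $K_p=\mathcal G(\mathbb Z_p)$ is a direct factor of $K$;
- the $p$-components of $\Xi$ lie in $K_p$.

**(S1) Prime ideals.** No Dedekind zeta function vanishes in $\operatorname{Re}s>31/32$ [CT26]. The Main Theorem of [Liu26] gives a larger half-plane. By the smoothed explicit formula [IK04, Chapter 5], a field $E$ of bounded degree therefore has $\gg P/\log P$ primes of degree one with norm in $(P,2P]$, as soon as $P\ge C(\log 3|\operatorname{disc}E|)^C$.

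**(S2) The spectral gap** [COU01], [GMO08, §3]. Let $G(\mathbb A)^+$ be the image of the adelic points of the simply connected cover. Let $\Pi$ be the projection of $L^2([G])$ onto the $G(\mathbb A)^+$-invariant functions. After enlarging $p_0$, there is $\theta>0$ with the following property. Let $p\ge p_0$, and let $a$ be the value at $p$ of a cocharacter of $\mathcal G$ that is nontrivial in each $\mathbb Q$-simple factor. Then the operator
$$\mathsf T_a\varphi(y)=\int_{K_p}\varphi(yka)\,dk$$
has norm at most $p^{-\theta}$ on the $K_p$-invariant vectors of $\ker\Pi$. By strong approximation, the orbits of $G(\mathbb A)^+K_\infty K$ on $[G]$ are the preimages of the components of $S$.

**(S3) Reduction theory** [Bor69]. For $y\in[G]$, choose measurably a representative $\omega(y)\in G(\mathbb R)\times\Xi K$ that minimizes the operator norm $\|\omega_\infty\|=\|\omega_\infty^{-1}\|$. Call the minimum $\|y\|$. Then $1+\log\|y\|\asymp1+\operatorname{dist}(y,\Omega)$, and
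$$\|y\|\ll\Bigl(\min_{0\ne v\in\mathfrak g(\mathbb Q)}\operatorname{ht}(v;\omega(y))\Bigr)^{-C},\qquad \operatorname{vol}\{\|y\|>R\}\ll R^{-1/C}.$$

There are $O(R^C)$ rational matrices with bounded denominator and entries $O(R^2)$. Hence, for $\|y\|\le R$, $r\le1$ and any open subgroup $K'\subset K$,
$$\operatorname{vol}(yB_rK')\gg r^{2d}R^{-C}[K:K']^{-1}. \tag{2.2}$$

### 2.3. Integrality of the Hodge decomposition

**Lemma 2.1.** *There is a positive integer $\Delta\ll D^C$, divisible by the primes ramified in $E$, such that $|\operatorname{disc}E|\ll\Delta^C$ and the following hold for every lift $\tilde y$.*

1. *A $T_{\tilde y}$-stable rational subspace of $\mathfrak g$ has height at least $1$ at $\tilde y$.*
2. *Let $e$ be the projector onto a weight space of $\lambda_{\tilde y}$ in $\mathfrak g_E$. Then $\Delta e$ preserves $\mathfrak g(\tilde y)\otimes\mathcal O_E$. For every embedding $\sigma:E\to\mathbb C$, the projector $\tilde y_\infty^{-1}\sigma(e)\tilde y_\infty$ is orthogonal.*
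3. *Every rational subspace of $\mathfrak g$ has height $\gg D^{-C}$ at $\tilde y$. In particular, $\|y\|\ll D^C$ on $\mathcal Y$.*

*Proof.* Conjugating by $\gamma$, we may assume that $\tilde y=tg$.

*1. Stable subspaces.* The primitive Plücker vector $v$ of a stable subspace is fixed by $T$, hence by $h(i)$. Therefore $\|\tilde y_\infty^{-1}v\|^2=b(v,v)$, which is a positive integer.

*2. The projectors.* The lattice $\operatorname{Lie}T\cap\mathfrak g(g)$ has covolume $D$. By (1), its nonzero vectors have length at least $1$. Minkowski's second theorem shows that all its successive minima are $O(D)$. It thus contains an element $\xi$ of length $O(D)$ on which the distinct weights of $T$ in $\mathfrak g$ take distinct values.

The operator $\operatorname{ad}\xi$ preserves each lattice $\mathfrak g(tg)$. Its eigenvalues are algebraic integers of size $O(D)$. Let $\Delta$ be the absolute discriminant of its minimal polynomial. The splitting field of this polynomial splits $T$ and so contains $E$. This gives the assertions about $E$.

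By Lagrange interpolation, $\Delta$ times each $T$-weight projector is a polynomial in $\operatorname{ad}\xi$ with algebraic integer coefficients. Each $\sigma(e)$ is a sum of such projectors. The weight spaces of the compact group $\tilde y_\infty^{-1}T(\mathbb R)\tilde y_\infty\subset K_\infty$ are orthogonal. This proves (2).

*3. Arbitrary subspaces.* Let $0\ne v\in\mathfrak g(\tilde y)$. The span of the vectors $(\operatorname{ad}\xi)^jv$ is $T$-stable; let $k$ be its dimension. Its height is at least $1$, and it is $O(D^C\|\tilde y_\infty^{-1}v\|^k)$. Hence $\|\tilde y_\infty^{-1}v\|\gg D^{-C}$. Minkowski's first theorem and (S3) now give (3). ∎

Call a prime $\mathfrak p$ of $E$ *good* if it has degree one and its norm $p$ satisfies $p\ge p_0$ and $p\nmid\Delta$. Fix a sufficiently large constant $A$. By (S1) and Lemma 2.1, for every $P\ge\mathcal L^A$ there is a set $\mathcal P(P)$ of good primes with distinct norms in $(P,2P]$ such that
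$$|\mathcal P(P)|\gg P/\log P. \tag{2.3}$$

**Lemma 2.2.** *Let $V$ be a tensor space and $\tilde y$ a lift. Let $v$ be a primitive vector of $V(\tilde y)$ that is not fixed by $T_{\tilde y}$, and put $H=\max(1,\operatorname{ht}(v;\tilde y))$.*

1. *For all but $O(\mathcal L+\log H)$ good primes $\mathfrak p$, and for both signs,*
$$\|(\tilde y_pa_{\mathfrak p}^{\pm1})^{-1}v\|_p\ge p.$$
2. *Some component $v_j$ of $v$, of weight $j\ne0$ for $\lambda_{\tilde y}$, satisfies $\|\tilde y_\infty^{-1}v_j\|\gg(DH)^{-C}$.*

*Proof.* A rational vector fixed by $\lambda_{\tilde y}$ is fixed by its Galois conjugates, hence by $T_{\tilde y}$. So $v_j\ne0$ for some $j\ne0$, and $v_{-j}=\bar v_j$.

By Lemma 2.1(2), there is a fixed integer $c$ such that $\Delta^cv_{\pm j}$ are integral. The Cartan involution attached to $\tilde y$ acts on weight $j$ by $(-1)^j$. Therefore
$$\beta=\Delta^{2c}\,b(v_j,v_{-j})=\pm\Delta^{2c}\|\tilde y_\infty^{-1}v_j\|^2$$
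is a nonzero element of $\mathcal O_E$. Since the conjugate projectors are orthogonal, all conjugates of $\beta$ are at most $\Delta^{2c}H^2$ in absolute value. The inequality $|N_{E/\mathbb Q}\beta|\ge1$ gives (2).

At most $O(\mathcal L+\log H)$ primes divide $\beta$. At any other good prime, $V(\tilde y)\otimes\mathbb Z_p$ is the direct sum of its weight lattices, and both $v_j$ and $v_{-j}$ are primitive. The vector $\lambda_{\tilde y}(p)^{\mp1}v$ therefore has norm at least $p^{|j|}$ relative to this lattice. This is (1). ∎

**Lemma 2.3.** *There is a constant $\kappa\ge1$ such that $\nu\{\|y\|>Q^\kappa\}\le1/Q$ for all $Q\ge\mathcal L^A$.*

See Appendix A for the proof.

## 3. Period points and hypersurfaces

Let $\check X\subset\mathbb P(\bigwedge^d\mathfrak g_{\mathbb C})$ be the $G(\mathbb C)$-orbit of $\mathfrak g^{-1}$. It is an irreducible projective variety of dimension $d$, independent of $x$. The *period point* $z(y)\in\check X$ of $y\in\mathcal Y$ is the weight space of weight $-1$ for $\lambda_{\omega(y)}$. The degree of a closed subset of $\check X$ means the sum of the degrees of its irreducible components.

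**Lemma 3.1.** *There is a tensor space $(\rho,V_0)$ with the following property. If a subgroup $\Gamma\subset G(\mathbb Q)$ is not Zariski dense, then the linear span of $\rho(\Gamma)$ does not contain $\rho(G(\mathbb Q))$.*

*Proof.* By Minkowski's theorem, the orders of the finite subgroups of $\mathrm{GL}_N(\mathbb Q)$ divide a fixed integer $n$. Take $V_0=\bigoplus_{j=0}^n\mathfrak g^{\otimes j}$. Suppose the span contains $\rho(G(\mathbb Q))$. Then every polynomial of degree at most $n$ on $\operatorname{End}\mathfrak g$ that vanishes on $\Gamma$ vanishes on $G$.

Let $\mathfrak l\ne\mathfrak g$ be the Lie algebra of the Zariski closure of $\Gamma$. Preserving $\mathfrak l$ is a linear condition, so $\mathfrak l$ is an ideal. Thus $\Gamma$ has finite image in some $\mathbb Q$-simple factor $G_1$. The equation $\gamma^n=1$ on $\operatorname{Lie}G_1$ then holds on $\Gamma$ but not on $G$, a contradiction. ∎

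**Proposition 3.2.** *There is $\delta_1>0$ with the following property. Let $\mathcal L^A\le Q\le M^{\delta_1}$, and let $Z\subsetneq\check X$ be Zariski closed of degree at most $Q$. Then*
$$\nu\{y:z(y)\in Z\}\le1/Q.$$

*Proof.* We use induction on $k=\dim Z$, decreasing $\delta_1$ at each step. The empty set starts the induction. Suppose the assertion fails. Replacing $Z$ by a component, we may assume that it is irreducible and that $\nu\{z(y)\in Z\}>Q^{-2}$.

Let $G$ act on $\operatorname{End}V_0$ by left multiplication. This is a sum of copies of $V_0$, hence a tensor space. Put $R=Q^{4\kappa}$. There is a constant $C_1$ such that
$$R^{-C_1}\le\frac{\operatorname{ht}(v;\omega(y))}{\operatorname{ht}(v;1)}\le R^{C_1} \tag{3.1}$$
whenever $\|y\|\le R$ and $v$ is a nonzero rational vector in an exterior power of $\operatorname{End}V_0$. Put $P=Q^c$, where $c>4\kappa C_1$ is a large constant, and let $\mathcal P=\mathcal P(P)$.

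*1. Removing the intersections.* Let $\Gamma_0$ be the set of elements of $G(\mathbb Q)$ of the form
$$\omega(y)\,a_{\mathfrak p}^{-1}a_{\mathfrak p'}\,\omega(y')^{-1},\qquad \|y\|,\|y'\|\le R,\quad \mathfrak p,\mathfrak p'\in\mathcal P.$$
Each such matrix has entries $O(R^2)$ and a common denominator $O(P^2)$. Hence $|\Gamma_0|\le Q^C$. Put
$$Z'=\bigcup_{\gamma\in\Gamma_0,\ \gamma Z\ne Z}(Z\cap\gamma^{-1}Z).$$
Then $\dim Z'<k$, and $\deg Z'\le Q^C$ by Bézout's inequality. The induction hypothesis, applied with a larger power of $Q$, gives $\nu\{z(y)\in Z'\}\le Q^{-4}$. By Lemma 2.3, the set
$$\mathcal E=\{y\in\mathcal Y:\|y\|\le R,\ z(y)\in Z\smallsetminus Z'\}$$
has measure at least $\frac12Q^{-2}$.

*2. Elements that stabilize $Z$.* By (2.1) and the Cauchy–Schwarz inequality,
$$\nu(\mathcal E)^2\le\int\Bigl(\mathop{\mathbb E}_{\mathfrak p}\mathbf 1_{\mathcal E}(ya_{\mathfrak p})\Bigr)^2d\nu(y)=\mathop{\mathbb E}_{\mathfrak p,\mathfrak p'}\nu\{y\in\mathcal E:ya_{\mathfrak p'}^{-1}a_{\mathfrak p}\in\mathcal E\}.$$
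So there are $y_0\in\mathcal E$ and a set $\mathcal R\subset\mathcal P^2$ of density at least $\frac12Q^{-2}$ such that $y_0a_{\mathfrak p'}^{-1}a_{\mathfrak p}\in\mathcal E$ for $(\mathfrak p,\mathfrak p')\in\mathcal R$. With $\omega_0=\omega(y_0)$, write
$$\omega(y_0a_{\mathfrak p'}^{-1}a_{\mathfrak p})=\gamma_{\mathfrak p\mathfrak p'}\,\omega_0\,a_{\mathfrak p'}^{-1}a_{\mathfrak p},\qquad\gamma_{\mathfrak p\mathfrak p'}\in\Gamma_0. \tag{3.2}$$
The corresponding period point is $\gamma_{\mathfrak p\mathfrak p'}z(y_0)$, and it lies in $Z$. Since $z(y_0)\in Z\smallsetminus Z'$, we conclude that $\gamma_{\mathfrak p\mathfrak p'}Z=Z$.

Let $\Gamma$ be the group generated by these elements. It is not Zariski dense, because $G(\mathbb C)$ acts transitively on $\check X$. The span $W$ of $\rho(\Gamma)$ is an algebra, and it is spanned by the images of words of bounded length in the generators. Its Plücker vector $v$ therefore has height at most $Q^C$, both at $1$ and at $\omega_0$. For small $\delta_1$ this bound is at most $D$. The group $\Gamma$ preserves $\mathbb Qv$.

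*3. The torus $T_{\omega_0}$ fixes $v$.* By (3.1) and (3.2), every pair in $\mathcal R$ satisfies
$$\operatorname{ht}(v;\omega_0a_{\mathfrak p'}^{-1}a_{\mathfrak p})\le R^{2C_1}\operatorname{ht}(v;\omega_0)<P^2\operatorname{ht}(v;\omega_0).$$
Suppose $T_{\omega_0}$ does not fix $v$. Then Lemma 2.2(1) shows that the left side is at least $P^2\operatorname{ht}(v;\omega_0)$, unless $\mathfrak p=\mathfrak p'$ or one of the two primes is exceptional. These pairs have density $O(\mathcal L/|\mathcal P|)$. For large $c$ this is less than $\frac12Q^{-2}$, a contradiction.

*4. A subgroup of small height.* Since $1\in W$, Step 3 gives $\rho(T_{\omega_0})\subset W$. Let $L$ be the identity component of the $\mathbb Q$-group $\rho^{-1}(W)$. It contains $T_{\omega_0}$, and it is proper by Lemma 3.1. Its Lie algebra is the kernel of $u\mapsto d\rho(u)\wedge v$. Hence
$$M\le\operatorname{ht}(\operatorname{Lie}L;\omega_0)\le Q^C,$$
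which is impossible if $\delta_1<1/C$. ∎

## 4. The sieve

### 4.1. Hecke neighbours

For a good prime $\mathfrak p$, put $K_{\mathfrak p}=K_p\cap a_{\mathfrak p}K_pa_{\mathfrak p}^{-1}$.

**Lemma 4.1.** *Let $\mathfrak p$ be good.*

1. *The bound (S2) applies to $a_{\mathfrak p}$. Moreover, $[K_p:K_{\mathfrak p}]\ll p^d$ and $K_p\subset G(\mathbb A)^+K_{\mathfrak p}$.*
2. *For $y\in\mathcal Y$, the coset $\omega(y)_pa_{\mathfrak p}K_p$ determines the reduction of $z(y)$ modulo $\mathfrak p$.*

*Proof.* By Lemma 2.1(2), the weight spaces of $g_p^{-1}\lambda_{\mathfrak p}g_p$ decompose $\mathfrak g_{\mathbb Z_p}$. This cocharacter therefore extends to $\mathcal G$. It defines a parabolic subgroup $\mathbf P^-$ with nonpositive weights, and an opposite unipotent radical $\mathbf U^+$.

Conjugation by $a_{\mathfrak p}^{-1}$ maps $\mathbf P^-(\mathbb Z_p)$ into $K_p$. Since the only positive weight is $1$, it does the same to the first congruence subgroup of $\mathbf U^+(\mathbb Z_p)$. Thus $K_{\mathfrak p}$ contains the full preimage of $\mathbf P^-(\mathbb F_p)$, which has index $O(p^d)$. This preimage and $\mathbf U^+(\mathbb Z_p)\subset G(\mathbb A)^+$ generate $K_p$. This proves (1).

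For (2), write $\omega=\omega(y)$. Since $\omega_p\in K_p$,
$$p\,\omega_pa_{\mathfrak p}\,\mathfrak g_{\mathbb Z_p}=p\,\lambda_\omega(p)\,\mathfrak g_{\mathbb Z_p}=\mathfrak g^{-1}_{\mathbb Z_p}\oplus p\,\mathfrak g^0_{\mathbb Z_p}\oplus p^2\mathfrak g^1_{\mathbb Z_p},$$
where the weights are those of $\lambda_\omega$ over $E_{\mathfrak p}$. The image of this lattice in $\mathfrak g_{\mathbb F_p}$ is the reduction of $z(y)$. ∎

### 4.2. The auxiliary polynomial

**Lemma 4.2.** *Let $P\ge\mathcal L^A$ and $1/P\le\varepsilon\le1$. For each $\mathfrak p\in\mathcal P(P)$, let $\mathcal B_{\mathfrak p}$ be a union of $O(\varepsilon P^d)$ lines through the origin in $\mathbb F_p^{d+1}$. There is a nonzero form $F\in\mathbb Z[X_0,\dots,X_d]$ of degree at most $P$ with the following property.*

*Let $w\in\mathcal O_E^{d+1}$ satisfy $F(w)\ne0$, and suppose all conjugates of its coordinates are $O(D^C)$. Then the proportion of $\mathfrak p\in\mathcal P(P)$ for which $w\bmod\mathfrak p\in\mathcal B_{\mathfrak p}$ is $O(\mathcal L\varepsilon^{1/(d+1)})$.*

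*Proof.* Put $m=\lfloor\varepsilon^{1/(d+1)}P\rfloor\ge1$. The integral forms of degree $m$ are a lattice of rank $\asymp m^d$. Those that vanish modulo $p$ on every $\mathcal B_{\mathfrak p}$ form a sublattice, and the logarithm of its index is
$$\ll\varepsilon P^d\sum_{P<p\le2P}\log p\ll m^{d+1}.$$
By the box principle, the sublattice contains a nonzero $F$ with coefficients $e^{O(m)}$.

The nonzero algebraic integer $F(w)$ has norm $e^{O(m\mathcal L)}$. It is therefore divisible by $O(m\mathcal L/\log P)$ primes of $\mathcal P(P)$. Now divide by (2.3). ∎

### 4.3. Non-concentration

For $\mathcal Q\subset\mathcal P(\mathcal L^A)$, let $K(\mathcal Q)\subset K$ be obtained by replacing $K_q$ with $K_{\mathfrak q}$ for each $\mathfrak q\in\mathcal Q$. By Lemma 4.1(1),
$$G(\mathbb A)^+K(\mathcal Q)=G(\mathbb A)^+K. \tag{4.1}$$

**Proposition 4.3.** *There is $\delta_0>0$ with the following property. Let $M^{-\delta_0}\le r\le\mathcal L^{-A}$, and let $K'=K(\mathcal Q)$ have index at most $1/r$ in $K$. Every right $K_\infty K'$-invariant Borel set $U\subset[G]$ satisfies*
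$$\nu(U)\ll\mathcal L\,\bigl(\operatorname{vol}(UB_r)+r\bigr)^{1/(d+1)}.$$

*Proof.* Put $\varepsilon=\min(1,\operatorname{vol}(UB_r)+r)$. Let $P=r^{-c}$ for a large constant $c$. Then $K_p\subset K'$ for all $\mathfrak p\in\mathcal P(P)$.

*1. Cells.* By Lemma 2.3, we have $\|y\|\le r^{-\kappa}$ outside a set of $\nu$-measure at most $r$. The elements of $G(\mathbb R)$ of norm at most $R$ have Haar measure $O(R^C)$. We can therefore divide the rest of $\mathcal Y$ into at most $r^{-C}$ measurable cells, each with an associated point $y_1$ satisfying $\|y_1\|\le r^{-\kappa}$ and
$$\omega(y)\in\omega(y_1)B_{r/2}K'\quad\text{throughout the cell}.$$
Fix a cell.

*2. Few neighbours lie near $U$.* For $\mathfrak p\in\mathcal P(P)$, let $\mathcal N_{\mathfrak p}$ be the set of cosets $uK_p\subset K_pa_{\mathfrak p}K_p$ with $y_1u\in UB_{r/2}$. Let $\varphi$ be the indicator function of $UB_r$. Then
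$$\mathsf T_{a_{\mathfrak p}}\varphi\ge\frac{|\mathcal N_{\mathfrak p}|}{[K_p:K_{\mathfrak p}]}\quad\text{on }y_1B_{r/2}K'.$$
By (4.1), the nonnegative function $\Pi\varphi$ is constant over each component of $S$. Hence $\Pi\varphi\ll\operatorname{vol}(UB_r)$ everywhere. Average the last display over $y_1B_{r/2}K'$, and apply (S2) to $\varphi-\Pi\varphi$. This gives
$$\frac{|\mathcal N_{\mathfrak p}|}{[K_p:K_{\mathfrak p}]}\ll\operatorname{vol}(UB_r)+P^{-\theta}\operatorname{vol}(y_1B_{r/2}K')^{-1/2}.$$
By (2.2), the last term is $O(r)$ when $c$ is large. Thus $|\mathcal N_{\mathfrak p}|\ll\varepsilon P^d$.

Let $y$ be in the cell, and write $\omega(y)=\omega(y_1)uk$ with $u\in B_{r/2}$ and $k\in K'$. If $ya_{\mathfrak p}\in U$, then $k_pa_{\mathfrak p}K_p\in\mathcal N_{\mathfrak p}$. By Lemma 4.1(2), the reduction of $z(y)$ modulo $\mathfrak p$ then lies in a set of $O(\varepsilon P^d)$ points. This set depends only on $\mathfrak p$ and the cell.

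*3. Integral coordinates.* Let $e$ be the weight projector of $\lambda_{\omega(y)}$ with image $z(y)$. By Lemma 2.1(2), a fixed integer multiple of $\Delta e$ is integral in a basis of $\mathfrak g_{\mathbb Z}$. The conjugates of its entries are $O(\Delta\|y\|^2)=O(D^C)$. A nonzero column of its $d$-th exterior power is an integral Plücker vector of $z(y)$, with conjugates $O(D^C)$.

Fix $d+1$ Plücker coordinates that are algebraically independent on the cone over $\check X$. Let $w(y)\in\mathcal O_E^{d+1}$ consist of those coordinates of this vector. By Step 2, there are sets $\mathcal B_{\mathfrak p}$ as in Lemma 4.2 such that, on the cell,
$$ya_{\mathfrak p}\in U\implies w(y)\bmod\mathfrak p\in\mathcal B_{\mathfrak p}.$$
Let $F$ be the form supplied by that lemma. It does not vanish identically on $\check X$.

*4. Conclusion.* Let $Z\subset\check X$ be the union, over all cells, of the zero sets of these forms. It is a proper closed subset of degree at most $r^{-C}$. For small $\delta_0$, Proposition 3.2 gives $\nu\{z(y)\in Z\}\le r$. By (2.1) and Lemma 4.2,
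$$\nu(U)=\int\mathop{\mathbb E}_{\mathfrak p\in\mathcal P(P)}\mathbf 1_U(ya_{\mathfrak p})\,d\nu(y)\le2r+O\bigl(\mathcal L\varepsilon^{1/(d+1)}\bigr).\qquad∎$$

## 5. Proof of the main theorem

### 5.1. The upper bound

Put $r_0=M^{-\delta_0}$, and take $\delta\le\delta_0/A$. If $r_0>\mathcal L^{-A}$, then $M^{-\delta}>1/\mathcal L$ and $\eta\gg1$, so both parts of Theorem 1.1 are trivial. We therefore assume that $r_0\le\mathcal L^{-A}$.

Proposition 4.3 with $K'=K$ gives Theorem 1.1(1) at radius $r_0$. The bound increases with the radius, so it also holds at $M^{-\delta}$.

### 5.2. Amplification

Let $f$ be as in Theorem 1.1(2), and put $f_0=f-\Pi f$. On each component, $\Pi f$ is the mean of $f$. Hence
$$\mu_x(f)-\operatorname{vol}_x(f)=\nu(f_0),\qquad|f_0|\le2,\qquad\|f_0\|_2\le1.$$

*1. The average.* For a small constant $c>0$, put
$$k=\Bigl\lfloor c\,\frac{\log M}{\log\mathcal L}\Bigr\rfloor,\qquad\tau=(2/3)^{k/3}.$$
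Since $k\le\mathcal L$, we can choose $\mathcal Q\subset\mathcal P(\mathcal L^A)$ with $k$ elements. For small $c$, Lemma 4.1 gives
$$[K:K(\mathcal Q)]\le(C\mathcal L^{Ad})^k\le1/r_0,$$
and we also have $\tau\ge r_0^{1/2}$. For $I\subset\mathcal Q$ let $a_I=\prod_{\mathfrak q\in I}a_{\mathfrak q}$, and define
$$\Phi(y)=2^{-k}\sum_{I\subset\mathcal Q}f_0(ya_I).$$
This function is $K_\infty K(\mathcal Q)$-invariant, and $\nu(\Phi)=\nu(f_0)$ by (2.1).

*2. Its mean square.* The inner product of the terms indexed by $I$ and $J$ is
$$\Bigl\langle\prod_{\mathfrak q\in I\smallsetminus J}\mathsf T_{a_{\mathfrak q}}\prod_{\mathfrak q\in J\smallsetminus I}\mathsf T_{a_{\mathfrak q}}^*\,f_0,\ f_0\Bigr\rangle.$$
Since $A$ is large, $q^{-\theta}\le1/3$ for $\mathfrak q\in\mathcal Q$. By (S2),
$$\|\Phi\|_2^2\le\prod_{\mathfrak q\in\mathcal Q}\frac{1+q^{-\theta}}2\le(2/3)^k=\tau^3.$$

*3. The exceptional set.* Let $U=\{|\Phi|>2\tau\}$. Right translation by $B_{r_0}$ changes $\Phi$ by at most $M^\delta r_0\le\tau$. Therefore $UB_{r_0}\subset\{|\Phi|>\tau\}$, which has volume at most $\tau$. Proposition 4.3 gives
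$$|\nu(\Phi)|\le2\tau+2\nu(U)\ll\mathcal L\,\tau^{1/(d+1)}.$$
After decreasing $\delta$, this is $O(\eta)$. Theorem 1.1 is proved. ∎

### 5.3. Small balls and logarithmic singularities

*Proof of Corollary 1.2.* Let $s(z)$ be the sign of $\mu_x(B(z,r))-\operatorname{vol}_x(B(z,r))$, and put
$$f(y)=r^{-2d}\int_{B(y,r)}s(z)\,dz.$$
Two balls of radius $r$ whose centres are at distance $t\le r$ have a symmetric difference of volume $O(tr^{2d-1})$. So $f$ is bounded and has Lipschitz constant $O(1/r)$. By Fubini's theorem, the integral in the corollary equals $r^{2d}(\mu_x(f)-\operatorname{vol}_x(f))$. Apply Theorem 1.1(2) to a fixed multiple of $f$. ∎

*Proof of Corollary 1.3.* Constants may now depend on $\Sigma$ and $\Omega$.

*1. The closest conjugate.* We show that $\psi\ll\mathcal L$ on the orbit once $M$ is large. The term $\operatorname{dist}(y,\Omega)$ is covered by Lemma 2.1(3).

A component of $\Sigma$ is the image of $L(\mathbb R)^0g'$. Here $L\ne G$ is a connected reductive $\mathbb Q$-subgroup, $g'\in G(\mathbb A)$, and $g'_\infty h_0$ factors through $L$. The group $L$ is not normal, since every point of $X$ is nontrivial in each $\mathbb Q$-simple factor. So the connected normalizer $L'$ of $L$ is a proper reductive subgroup. The Plücker vectors $v$ and $v'$ of $\operatorname{Lie}L$ and $\operatorname{Lie}L'$, taken primitive at $g'$, are fixed by $L$.

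Suppose $y\in\mathcal Y$ lies at distance less than $\varepsilon\le1$ from this component. It has a lift $\tilde y\in L(\mathbb R)^0g'B_\varepsilon K$. At this lift, $v$ and $v'$ have height $O(1)$. Moreover, $\tilde y_\infty^{-1}v$ is within $O(\varepsilon)$ of a vector fixed by $h_0$. Hence $\|\tilde y_\infty^{-1}v_j\|\ll\varepsilon$ for all $j\ne0$.

If $T_{\tilde y}$ fixes $v$, then $T_{\tilde y}\subset L'$, and so $M\ll1$. Otherwise Lemma 2.2(2) gives $\varepsilon\gg D^{-C}$, as required.

*2. Uniform integrability.* The components of $\Sigma$ are immersed totally geodesic subvarieties of finite volume and positive codimension. Their $\varepsilon$-neighbourhoods have volume $O(\varepsilon^2)$. Together with (S3), this gives $\operatorname{vol}\{\psi>t\}\ll e^{-t/C}$.

The $e^{-t}$-neighbourhood of $\{\psi>t\}$ lies in $\{\psi>t-2\}$. For $1\le t\le\delta\log M$, apply Theorem 1.1(2) to a Lipschitz majorant supported in this neighbourhood. For larger $t$, use monotonicity. Along an admissible sequence we obtain
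$$\mu_x\{\psi>t\}\ll e^{-t/C}+\mathcal L^{-2}\qquad(t\ge1).$$
By Step 1, the left side vanishes for $t\ge C\mathcal L$. Consequently,
$$\int_{\psi>t}\psi\,d\mu_x+\int_{\psi>t}\psi\,d\!\operatorname{vol}_x\ll te^{-t/C}+\mathcal L^{-1}.$$

*3. Passage to the limit.* Multiply $f$ by a continuous cutoff with values in $[0,1]$ and compact support in $S\smallsetminus\Sigma$, equal to $1$ on $\{\psi\le t\}$. The product is a uniform limit of bounded Lipschitz functions. By Theorem 1.1(2), the difference of its two integrals tends to zero. Step 2 bounds the remainder, and we let $t\to\infty$. ∎

## Appendix A. Proof of Lemma 2.3

Put $P=Q^2$ and $\mathcal P=\mathcal P(P)$. For a lift $\tilde y$ of $y$ and a rational subspace $\mathfrak w\subset\mathfrak g$ of dimension $k$, set
$$\alpha(\mathfrak w;\tilde y)=\frac{P^{-3Nk(N-k)}}{\operatorname{ht}(\mathfrak w;\tilde y)},\qquad\alpha(y)=\max_{\mathfrak w}\alpha(\mathfrak w;\tilde y).$$
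The zero subspace has height $1$. By Lemma 2.1(3), $\alpha\ll D^C$ on $\mathcal Y$. For $\mathfrak p\in\mathcal P$, translation by $a_{\mathfrak p}$ changes each height by a factor at most $p^d\le P^N$.

*1. Contraction.* Suppose $\alpha(y)>P^{2N}$. Call $\mathfrak w$ *dominant* if $\alpha(\mathfrak w;\tilde y)\ge P^{-2N}\alpha(y)$. A dominant subspace has height less than $1$. By Lemma 2.1(1), it is not $T_{\tilde y}$-stable.

Heights satisfy
$$\operatorname{ht}(\mathfrak w\cap\mathfrak w')\operatorname{ht}(\mathfrak w+\mathfrak w')\le\operatorname{ht}(\mathfrak w)\operatorname{ht}(\mathfrak w').$$
If $\mathfrak w\ne\mathfrak w'$ were dominant and of equal dimension, the concavity of $k(N-k)$ would give
$$\alpha(y)^2\ge\alpha(\mathfrak w\cap\mathfrak w')\,\alpha(\mathfrak w+\mathfrak w')\ge P^{6N}\alpha(\mathfrak w)\,\alpha(\mathfrak w')\ge P^{2N}\alpha(y)^2.$$
So there is at most one dominant subspace in each dimension.

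By Lemma 2.2(1), all but $O(\mathcal L)$ primes of $\mathcal P$ multiply the height of every dominant subspace by at least $P$. The other subspaces contribute at most $P^{-N}\alpha(y)$ after translation. Thus $\alpha(ya_{\mathfrak p})\le\alpha(y)/P$ for all but $O(\mathcal L)$ primes.

*2. Iteration.* Let $u\ge P^{3N}$. If $\alpha(ya_{\mathfrak p})>u$, then $\alpha(y)>P^{2N}$. Hence either $\alpha(y)>Pu$, or $\mathfrak p$ is one of the exceptional primes for $y$. By (2.1),
$$\nu\{\alpha>u\}\le\nu\{\alpha>Pu\}+O(\mathcal L/|\mathcal P|).$$
After $O(\mathcal L)$ iterations, the set on the right no longer meets $\mathcal Y$. Therefore, when $A$ is large,
$$\nu\{\alpha>P^{3N}\}\le C\mathcal L^2\,\frac{\log P}{P}\le\frac1Q.$$
If $\alpha(y)\le P^{3N}$, every rational line has height at least $P^{-3N^2}$. By (S3), $\|y\|\le Q^\kappa$ for a suitable constant $\kappa$. ∎

## Notation and conventions

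| Symbol | Meaning | Defined in |
|---|---|---|
| $S$, $d$ | the Shimura variety and its complex dimension | §1 |
| $T$, $E$, $\lambda$ | torus, reflex field and Hodge cocharacter of $x$ | §§1, 2.1 |
| $D$, $M$, $\mathcal L$ | height of $T$; least height of a proper subgroup containing $T$; $\log(16D)$ | §1 |
| $\mu_x$, $\operatorname{vol}_x$ | orbit measure and comparison measure | §1 |
| $\nu$, $\mathcal Y$, $a_{\mathfrak p}$ | adelic orbit measure, its support, and the translations preserving it | §2.1 |
| $\omega(y)$, $\lVert y\rVert$ | reduced representative and its norm | §2.2 |
| $\mathcal P(P)$ | good primes with distinct norms in $(P,2P]$ | §2.3 |
| $\check X$, $z(y)$ | flag variety and period point | §3 |
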